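\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\mc}{\mathcal}
\newcommand{\bw}{\mathbf w}
\newcommand{\bx}{\mathbf x}
\newcommand{\bz}{\mathbf z}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\Wr}{Wr}

\begin{document}

\title[The binary Goldbach problem for almost all exponents]{The binary Goldbach problem for almost all exponents near one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For almost every $c$ in $(1,25/24)$, we prove that \emph{every} large integer has the form
\[[p_1^c]+[p_2^c]\]
with $p_1,p_2$ prime, and that
\[|p_1^c+p_2^c-R|<R^{-\eta}\]
is soluble in primes for \emph{every} large real $R$, where $\eta=\eta(c)>0$. In both problems we obtain a lower bound of the expected order for the number of solutions. The exceptional exponents in $(1,1+\beta)$ form a set of Hausdorff dimension at most $\frac12+22\beta$.
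\end{abstract}

\maketitle

\section{Introduction}

Fix a real number $c>1$ that is not an integer. This paper concerns the inequality
\begin{equation}\label{ineq}
|p_1^c+p_2^c-R|<R^{-\eta}
\end{equation}
and the equation
\begin{equation}\label{eqn}
[p_1^c]+[p_2^c]=r,
\end{equation}
both to be solved in primes. They are the analogues of the binary Goldbach problem for a fractional exponent. Piatetski-Shapiro \cite{ps} introduced the inequality with more summands, and Tolev \cite{tol} showed that three primes are enough when $c$ is near 1. With two primes, the known theorems allow exceptional values of $R$ or $r$. There appears to be no $c>1$ for which either problem was known to be soluble whenever $R$ or $r$ is large. We show that almost every $c$ in an interval has this property.

Put $X=R^{1/c}$ in \eqref{ineq} and $X=r^{1/c}$ in \eqref{eqn}. As in Baker \cite{bak}, we count solutions with $X/8<p_1,p_2\le X$, and we call the counts $\mc A(R)$ and $\mc B(r)$ respectively. The conjectured lower bounds are
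\begin{align}
\mc A(R)&\gg \frac{R^{\frac2c-1-\eta}}{(\log R)^2},\label{lowA}\\[1mm]
\mc B(r)&\gg \frac{r^{\frac2c-1}}{(\log r)^2}.\label{lowB}
\end{align}
Here the implied constants, and the meaning of `large', may depend on $c$ and $\eta$.

\begin{thm}\label{thm1}
For almost every $c\in\left(1,\frac{25}{24}\right)$, and every $\eta$ with $0\le\eta<\frac{25}{24c}-1$, the bound \eqref{lowA} holds for all large $R$.
\end{thm}

Earlier results, valid for \emph{almost all} $R$, include
\[c<\tfrac{15}{14}\ \ \text{(Laporta \cite{lap1})},\qquad c<\tfrac{39}{29},\ c\ne\tfrac43\ \ \text{(Baker \cite{bak})}.\]
Write $H(c)$ for the least number of primes that suffices in Piatetski-Shapiro's inequality. One prime is never enough, so Theorem \ref{thm1} gives the exact value $H(c)=2$ for almost every $c\in(1,25/24)$.

\begin{thm}\label{thm2}
For almost every $c\in\left(1,\frac{25}{24}\right)$, the bound \eqref{lowB} holds for all large integers $r$.
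\end{thm}

Earlier results on solubility for \emph{almost all} $r$ include
\[c<\tfrac{17}{16}\ \ \text{(Laporta \cite{lap2})},\qquad c<\tfrac{24}{19}\ \ \text{(Baker \cite{bak2})}.\]
Results for all large $r$ have required at least one variable that need not be prime. Konyagin \cite{kon} treated two integers for $c<3/2$, and Kumchev \cite{kum} a prime and an integer for $c<16/15$. For $c<29/28$, Petrov and Tolev \cite{pt} used a prime and an integer with at most $[52/(29-28c)]+1$ prime factors. They conjectured that two prime factors would do for $c$ near 1. The related equation $[p_1^c]+p_2=r$ is studied in \cite{ggl}, for $c<13/15$ and on average over $c$.

Let $\mc E$ be the set of $c>1$ for which \eqref{lowB} is false, or \eqref{lowA} is false for every $\eta>0$.

\begin{thm}\label{thm3}
For $0<\beta<\frac1{44}$, the set $\mc E\cap(1,1+\beta)$ has Hausdorff dimension at most $\frac12+22\beta$.
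\end{thm}

The method does not settle either problem for any individual $c$, and it falls short of the conjectured range $1<c<2$.

The usual treatment of the minor arc cannot give these theorems. The mean square of $\sum_{p\le X}e(p^cx)$ over a unit interval has order $X/\log X$, which exceeds the expected number of solutions, and averaging over $c$ does not alter this. We use a maximal inequality instead. In logarithmic coordinates the relevant curves are
\begin{equation}\label{curve}
e^{c(u-\ell)}+e^{c(v-\ell)}=1 .
\end{equation}
We write \eqref{curve} as $v=\gamma_{c,\ell}(u)$. The map $\gamma_{c,\ell}$ is its own inverse. By the \emph{spectrum} of a function we mean the support of its distributional Fourier transform.

\begin{thm}\label{thm4}
There is a number $t_*\in(\frac13,\frac12)$ with the following property. Let $c_*>0$, let $\delta$ be sufficiently small in terms of $c_*$, and put
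\[u_*=c_*^{-1}\log t_*,\qquad U=[u_*-\delta,u_*+\delta].\]
Let $\frac12<\alpha\le1$, and let $\nu$ be a Borel measure on $[c_*-\delta,c_*+\delta]$ with $\nu(J)\le|J|^\alpha$ for all intervals $J$. Let $T\ge2$, $Q\ge1$. Suppose that $b$ is continuous, has spectrum in $\{T/2\le|t|\le2T\}$, and satisfies
\begin{equation}\label{hypb}
|b|\le Q,\qquad \int_J|b|\le|J|\quad\text{for all intervals with }|J|\ge T^{-2/3}.
\end{equation}
Then for $a\in L^2(U)$,
\[\int\sup_{|\ell|\le\delta}\left|\int_Ua(u)\,b(\gamma_{c,\ell}(u))\,du\right|d\nu(c)\ll Q^{13/24}\,T^{-\kappa+\ve}\,\|a\|_{L^2(U)},\]
where $\kappa=\frac1{24}$ if $\alpha=1$, and $\kappa=\frac{2\alpha-1}{42}$ if $\alpha<1$.
\end{thm}

The argument has three stages.
\medskip

(i) For a nondegenerate family of curves with four parameters, a bounded function of frequency $T$ has a large mean on at most about $T$ curves, counted at resolution $1/T$ (Section \ref{sec2}).

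(ii) Choose one curve \eqref{curve} for each $c$. This gives about $T$ curves, which is just too few. Cauchy's inequality replaces them by the compositions $\gamma_{c_1,\ell_1}\circ\gamma_{c_2,\ell_2}$. A Wronskian calculation shows that these depend on four independent parameters, so that there are about $T^2$ of them. Now (i) yields Theorem \ref{thm4} (Sections \ref{sec3} and \ref{sec4}).

(iii) Theorem \ref{thm4} disposes of the high frequencies of the primes, which form our `minor arc'. The low frequencies (the `major arc') need only the prime number theorem in short intervals (Section \ref{sec5}).
\medskip

Stage (i) is a version of the local smoothing estimates of Lee, Lee and Oh \cite{llo} and Chen, Guo and Yang \cite{cgy}, and its proof follows the iteration in \cite{prs,bhs}. We give the details because we need weights and uniformity. The application of such estimates to thin sets of curves goes back to Wolff \cite{wol}; see also \cite{hklo}. Composing curves by means of Cauchy's inequality is familiar from the Elekes--R\'onyai problem \cite{rss}. Hong, Liang and Shen \cite{hls} exploit product structure in a related question on linear projections.

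Throughout, $e(\theta)=e^{2\pi i\theta}$, and $\|\theta\|$ is the distance from $\theta$ to the nearest integer. The letter $\ve$ denotes an arbitrarily small positive number, which may vary from line to line. Implied constants may depend on $\ve$, $c_*$, $\delta$ and $\alpha$.

\section{Lemmas for the minor arc}\label{sec2}

Call a bounded measurable function $F$ on $[0,1]\times\R$ \emph{admissible} if each $F(h,\cdot)$ is continuous with spectrum in $\{\frac12\le|t|\le2\}$. If $F$ is admissible, so is $F(h,y+Y(h))$ for any continuous real $Y$. For an interval $I\subseteq[0,1]$, put
\[M_I(F,Y)=\frac1{|I|}\int_IF(h,Y(h))\,dh,\qquad \|E\|_I=\sup_I\big(|E|+|I|\,|E'|\big).\]
We drop the subscript on $M$ when $I=[0,1]$.

\begin{lem}\label{lem1}
For $\omega=(s,t)\in\R\times I$, let $F_\omega(h,y)=F(h,y+s)\mathbf 1_{h\le t}$. There is a probability measure on $\R\times I$, depending only on $I$, such that
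\[|M_I(\chi F,Y+E)|\ll\|\chi\|_I\,(1+\|E\|_I)^3\ \mathbb E_\omega|M_I(F_\omega,Y)|\]
for all admissible $F$ and all real $C^1$ functions $\chi(h)$, $Y(h)$, $E(h)$.
\end{lem}

\begin{proof}
Take a Schwartz function $\Psi$ with $\widehat\Psi=1$ on $[-2,2]$. Then
\[\chi(h)F(h,Y(h)+E(h))=\int_\R F(h,Y(h)+s)\,\phi_s(h)\,ds,\]
where $\phi_s(h)=\chi(h)\Psi(E(h)-s)$. We have
\[\|\phi_s\|_I\ll\|\chi\|_I(1+\|E\|_I)^3(1+s^2)^{-1}.\]
Integrate by parts in $h$. The lemma follows, with $s$ distributed as $ds/\pi(1+s^2)$, and $t$ as the average of the uniform measure on $I$ and the unit mass at its right endpoint.
\end{proof}

\begin{lem}[Decoupling]\label{lem2}
Let $k\in\{1,2,3\}$ and $q=k(k+1)$. Divide $[0,1]$ into $n$ equal intervals $I'$. Suppose that $G_{I'}\in L^q(\R^{k+1})$ has spectrum within distance $n^{-k}$ of
\[\{t(1,h,\ldots,h^k):h\in I',\ \tfrac12\le|t|\le2\}.\]
Then
\[\Big\|\sum_{I'}G_{I'}\Big\|_q^q\ll n^{\frac q2-1+\ve}\sum_{I'}\|G_{I'}\|_q^q.\]
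\end{lem}

\begin{proof}
For $k=1$ this is Plancherel's theorem. For $k=2,3$ it is the conical form of the theorems of Bourgain and Demeter \cite{bd} and Bourgain, Demeter and Guth \cite{bdg}. See \cite{bghs}, or \cite[Theorem 3.1]{llo} for the equivalent statement about extension operators.
\end{proof}

\begin{lem}\label{lem3}
Let $k,q$ be as in Lemma \ref{lem2}. Divide $I=[h_0,h_0+|I|]$ into $n$ equal intervals $I'$, and let $P_{\bx}(h)=\sum_{i\le k}x_i(h-h_0)^i$. Let $B\subset\R^{k+1}$ be a box with centre $\bx_B$ and sides $n^k|I|^{-i}$ $(0\le i\le k)$, and put
\[D_B(\bx)=1+\max_{i\le k}\,n^{-k}|I|^i\,|x_i-x_{B,i}|.\]
Then for admissible $F$,
\[\int_B|M_I(F,P_\bx)|^q\,d\bx\ll n^{-\frac q2-1+\ve}\sum_{I'}\int_{\R^{k+1}}|M_{I'}(F,P_\bx)|^q\,D_B(\bx)^{-100}\,d\bx.\]
\end{lem}

\begin{proof}
Rescale so that $I=[0,1]$; then $B$ is a cube of side $n^k$. Let $\psi$ be a Schwartz function with spectrum in the unit ball and $|\psi|\ge1$ on $[-1,1]^{k+1}$. Apply Lemma \ref{lem2} to
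\[G_{I'}(\bx)=n^{-1}\psi(n^{-k}(\bx-\bx_B))\,M_{I'}(F,P_\bx).\qedhere\]
\end{proof}

\begin{lem}\label{lem4}
There is an absolute constant $\delta_0>0$ with the following property. Let $Y_\bw$ $(\bw\in\R^4)$ be real functions in $C^4[0,1]$ whose first four Taylor coefficients at $0$ are $w_0,\ldots,w_3$, and suppose that
\begin{equation}\label{lip}
\sup_{[0,1]}\big|Y^{(4)}_\bw-Y^{(4)}_{\bw'}\big|\le\delta_0|\bw-\bw'|\qquad(\bw,\bw'\in\R^4).
\end{equation}
Let $T\ge2$, and let $g\ge0$ have mean $O(1)$ on every subinterval of $[0,1]$ of length at least $T^{-1/2}$. Then for admissible $F$ with $|F(h,y)|\le g(h)$,
\[\int_{|\bw|\le T}|M(F,Y_\bw)|^{12}\,d\bw\ll T^{1+\ve}\int_0^1g^2 .\]
\end{lem}

\begin{proof}
Absorbing $Y_{\mathbf 0}$ into $F$, we may suppose that $Y_{\mathbf 0}=0$. Fix a large integer $m$. On increasing $T$ by a bounded factor, we may also suppose that $T=n^{6m}$ with $n\in\mathbb N$. Let $\Omega(\bw)=(1+|\bw|/T)^{-5}$ and
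\[S_q(I)=\sup_F\ T^{-4}\int_{\R^4}|M_I(F,Y_\bw)|^q\,\Omega(\bw)\,d\bw,\]
the supremum being over admissible $F$ with $|F|\le g$. This class is closed under $F\mapsto F_\omega$. Let $S_{q,j}$ be the mean of $S_q(I)$ over the partition of $[0,1]$ into $n^j$ equal intervals. We claim that, for $k\in\{1,2,3\}$ and $q=k(k+1)$,
\begin{equation}\label{step}
S_{q,j}\ll n^{-\frac q2+\ve}\,S_{q,j+1}\qquad\text{if }j\ge3\text{ and }k(j+1)\le6m.
\end{equation}

Let $I=[h_0,h_0+n^{-j}]$, and let $\bx=(x_0,\ldots,x_3)$ list the first four Taylor coefficients of $Y_\bw$ at $h_0$. By \eqref{lip}, the map $\bw\mapsto\bx$ is a bounded unipotent linear map plus a map with Lipschitz constant $O(\delta_0)$. For small $\delta_0$ it is therefore a bi-Lipschitz bijection of $\R^4$ fixing $\mathbf 0$. So $\Omega(\bw)d\bw\asymp\Omega(\bx)d\bx$, and we use $\bx$ as the parameter.

Fix the $x_i$ with $i>k$, and tile the space of the remaining coordinates by boxes $B$ as in Lemma \ref{lem3}. Their sides are at most $n^{k(j+1)}\le T$. Write $Y_\bw=P_\bx+E_\bx$. The difference $E_\bx-E_{\bx_B}$ vanishes to fourth order at $h_0$. Hence \eqref{lip} and the condition $j\ge3$ give
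\[\|E_\bx-E_{\bx_B}\|_I\ll n^{-4j}n^{k(j+1)}D_B(\bx)\le D_B(\bx).\]
We use Lemma \ref{lem1} to replace $E_\bx$ by $E_{\bx_B}$ on $B$. Next we apply Lemma \ref{lem3} to $F_\omega(h,y+E_{\bx_B}(h))$. Finally we use Lemma \ref{lem1} on each $I'$ to restore $E_\bx$, at the cost of a factor $D_B^{3q}\le D_B^{36}$. With H\"older's inequality, this gives
\[\int_B|M_I(F,Y_\bw)|^q\ll n^{-\frac q2-1+\ve}\sum_{I'}\mathbb E_{\omega,\omega'}\int_{\R^{k+1}}|M_{I'}((F_\omega)_{\omega'},Y_\bw)|^q\,D_B^{-64}.\]
The functions $(F_\omega)_{\omega'}$ do not depend on $B$ or on the fixed coordinates. Moreover $\Omega(\bx)\asymp\Omega(\bx_B)$ on $B$, and
\[\sum_B\Omega(\bx_B)D_B(\bx)^{-64}\ll\Omega(\bx)\sum_BD_B(\bx)^{-59}\ll\Omega(\bx).\]
Multiply by $\Omega(\bx_B)$, sum over $B$, integrate over the fixed coordinates, and average over $I$. This proves \eqref{step}.

Since $M_I\ll1$ for $|I|\ge n^{-3m}=T^{-1/2}$, we may lower the exponent $q$ when $j\le3m$. Starting with H\"older's inequality, and using \eqref{step} for $k=3,2,1$ in turn, we find that
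\begin{align*}
S_{12,0}\le S_{12,3}&\ll T^\ve n^{-6(2m-3)}S_{12,2m},\\
S_{12,2m}\ll S_{6,2m}&\ll T^\ve n^{-3m}S_{6,3m},\\
S_{6,3m}\ll S_{2,3m}&\ll T^\ve n^{-3m}S_{2,6m}.
\end{align*}
Cauchy's inequality gives $S_{2,6m}\ll\int g^2$. Thus $S_{12,0}\ll T^{-3+3/m+\ve}\int g^2$, and $m$ is at our disposal.
\end{proof}

\section{The minor arc: composite curves}\label{sec3}

Write $z=(c,\ell)$ and $Z=[c_*-\delta,c_*+\delta]\times[-\delta,\delta]$. Let $V$ be the smallest interval containing all the sets $\gamma_z(U)$, $z\in Z$; its length is $O(\delta)$. For $\bz=(z_1,z_2)=(c_1,\ell_1,c_2,\ell_2)$ and $v\in V$, put
\[\Gamma_\bz=\gamma_{z_1}\circ\gamma_{z_2},\qquad J_v(\bz)=\big(\Gamma_\bz(v),\Gamma'_\bz(v),\Gamma''_\bz(v),\Gamma'''_\bz(v)\big).\]
These are analytic in $(\bz,v)$ on a fixed neighbourhood of $Z^2\times V$. We write $D$ for the derivative with respect to $\bz$.

\begin{lem}\label{lem5}
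One can choose $t_*\in(\frac13,\frac12)$ so that the following holds for small $\delta$. For each $\bz\in Z^2$ with $c_1\ne c_2$ there is a point $v_0\in V$ such that
\begin{align}
|\det DJ_v(\bz)|&\gg|c_1-c_2|^2\,|v-v_0|,\label{nd1}\\
|D\Gamma^{(4)}_\bz(v)\zeta|&\ll|v-v_0|^{-1}\,|DJ_v(\bz)\zeta|\label{nd2}
\end{align}
for all $v\in V\setminus\{v_0\}$ and $\zeta\in\R^4$.
\end{lem}

\begin{proof}
For $s<0$ let
\[G(s)=-s-(e^{-s}-1)\log(1-e^s),\qquad\text{so that}\quad G'(s)=e^{-s}\log(1-e^s).\]
Differentiating \eqref{curve} with $v$ fixed, and writing $s=c(u-\ell)$, we obtain
\[\frac{\partial u}{\partial\ell}=e^{-s},\qquad\frac{\partial u}{\partial c}=\frac{G(s)}{c^2}.\]
Now put $u=\gamma_{z_2}(v)=\gamma_{z_1}(\Gamma_\bz(v))$ and $s_i=c_i(u-\ell_i)$. Implicit differentiation shows that the derivatives of $\Gamma_\bz(v)$ with respect to $\ell_1,c_1,\ell_2,c_2$ are
\begin{equation}\label{grad}
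\frac1{\gamma'_{z_1}(\Gamma_\bz(v))}\left(-e^{-s_1},\ -\frac{G(s_1)}{c_1^2},\ e^{-s_2},\ \frac{G(s_2)}{c_2^2}\right).
\end{equation}
Take $s=s_1$ as the variable; note that $|ds/dv|\asymp1$. Then $s_2=s+\xi s+\mu$, where
\[\xi=c_2/c_1-1\ne0,\qquad\mu=c_2(\ell_1-\ell_2).\]
Let $\varpi=(\xi^2+\mu^2)^{1/2}$, which is $O(\delta)$, and define
\[f_1=e^{-s},\quad f_2=G(s),\quad f_3=\frac{e^{-s}-e^{-s-\xi s}}\xi,\quad f_4=\frac{G(s+\xi s+\mu)-G(s)}\varpi .\]
In the $C^5$ norm,
\[f_3=se^{-s}+O(\delta),\qquad f_4=\varpi^{-1}(\xi s+\mu)G'(s)+O(\delta).\]
The vector in parentheses in \eqref{grad} is obtained from $(f_1,f_2,\xi f_3,\varpi f_4)$ by a linear map that is independent of $v$ and has determinant $\asymp1$ in modulus. Write $\Wr$ for the Wronskian with respect to $s$, and let $\Theta=\Wr(f_1,f_2,f_3,f_4)$. It follows that every $4\times4$ minor of the matrix with rows $D\Gamma_\bz^{(i)}(v)$, $0\le i\le4$, is $O(|\xi|\varpi)$, while
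\[|\det DJ_v(\bz)|\asymp|\xi|\varpi\,|\Theta|.\]
By Cramer's rule, both \eqref{nd1} and \eqref{nd2} will follow from
\begin{equation}\label{theta}
|\Theta|\gg|v-v_0|.
\end{equation}

In the $C^2$ norm we have $\Theta=\varpi^{-1}(\xi A+\mu B)+O(\delta)$, where
\[A=\Wr(e^{-s},G,se^{-s},sG'),\qquad B=\Wr(e^{-s},G,se^{-s},G').\]
Jacobi's identity for Wronskians gives
\begin{equation}\label{jac}
\Wr(B,A)=\Wr(e^{-s},G,se^{-s})\,\Wr(e^{-s},G,se^{-s},G',sG').
\end{equation}
On multiplication by $t=e^s$, the last five functions become
\[1,\quad-t\log t-(1-t)\log(1-t),\quad\log t,\quad\log(1-t),\quad\log t\,\log(1-t).\]
These are linearly independent on $(0,1)$. Indeed, letting $t\to0$ and $t\to1$ removes the first, third and fourth from any linear relation. As $t\to0$, the other two are $-t\log t+t+o(t)$ and $-t\log t+o(t)$, so they are not proportional.

Linearly independent analytic functions have a Wronskian that is not identically zero. We may therefore choose $t_*\in(\frac13,\frac12)$ so that \eqref{jac} is nonzero at $s=\log t_*$. At this point $|\Theta|+|\Theta'|\gg1$, uniformly in $\bz$. If $\delta$ is small, then either $|\Theta|\gg1$ throughout $V$, or $|\Theta'|\gg1$ throughout $V$. In both cases \eqref{theta} holds with $v_0$ a point of $V$ at which $|\Theta|$ is least.
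\end{proof}

\section{The minor arc: proof of Theorem \ref{thm4}}\label{sec4}

We may suppose that $T$ is large. It suffices to bound
\[\Lambda=\int\theta(c)\int_Ua(u)\,b(\gamma_{c,\ell(c)}(u))\,du\,d\nu(c)\]
for arbitrary Borel functions with $|\theta(c)|=1$ and $|\ell(c)|\le\delta$. Let $\sigma$ be the image of $\nu\times\nu$ under $(c_1,c_2)\mapsto(c_1,\ell(c_1),c_2,\ell(c_2))$. Then
\begin{equation}\label{frost}
\sigma(\text{ball of radius }1/T)\ll T^{-2\alpha},\qquad\sigma\{|c_1-c_2|\le\lambda\}\ll\lambda^\alpha .
\end{equation}
Cauchy's inequality in $u$, followed by the substitution $v=\gamma_{z_2}(u)$, gives
\begin{equation}\label{cauchy}
|\Lambda|^2\le\|a\|_{L^2(U)}^2\int|K(\bz)|\,d\sigma(\bz),
\end{equation}
where
\[K(\bz)=\int_{\gamma_{z_2}(U)}b(\Gamma_\bz(v))\,\overline{b(v)}\,|\gamma'_{z_2}(v)|\,dv .\]
For an interval $I\subseteq V$, let $K_I(\bz)$ be the mean of this integrand over $I$.

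\begin{lem}\label{lem6}
Let $I\subseteq V$ have length $\rho\ge T^{-1/12}$, let $0<\lambda\le1$, and let $C$ be a constant. Let $\mc S=\mc S(I,\lambda)$ be the set of $\bz\in Z^2$ such that
\begin{equation}\label{good}
|\det DJ_v(\bz)|\ge C^{-1}\lambda^2\rho,\qquad|D\Gamma^{(4)}_\bz(v)\zeta|\le C\rho^{-1}|DJ_v(\bz)\zeta|
\end{equation}
for all $v\in I$ and $\zeta\in\R^4$. Then
\[\int_{\mc S}|K_I|^{12}\,d\sigma\ll Q^{13}\,T^{1-2\alpha+\ve}\,\lambda^{-10}\rho^{-11}.\]
\end{lem}

\begin{proof}
Put $\Delta=\lambda^2\rho$, and let $\delta_1$ be a small constant. If $\delta_1\Delta<1/T$, the trivial bound $K_I\ll Q$ is enough. Otherwise, cover $\mc S$ by $O(\Delta^{-4})$ closed balls $B$ of radius $\delta_1\Delta$ with centres $\bz_B\in\mc S$.

Let $\bz,\bz'$ lie in the doubled ball $2B$, and let $\zeta=\bz-\bz'$. For $v\in I$ and $i\le4$,
\[\Gamma^{(i)}_\bz(v)-\Gamma^{(i)}_{\bz'}(v)=D\Gamma^{(i)}_{\bz_B}(v)\zeta+O(\delta_1\Delta|\zeta|).\]
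The matrix $DJ_v$ is bounded, so \eqref{good} gives $|DJ_v(\bz_B)\zeta|\gg\Delta|\zeta|$. For small $\delta_1$ we deduce that $J_v$ is injective on $2B$, with Jacobian $\gg\Delta$ in modulus, and that
\[\big|\Gamma^{(4)}_\bz(v)-\Gamma^{(4)}_{\bz'}(v)\big|\ll\rho^{-1}|J_v(\bz)-J_v(\bz')|.\]
Thus $y(v)=J_v(\bz)-J_v(\bz')$ satisfies $|y'|\ll\rho^{-1}|y|$ on $I$. By Gronwall's inequality,
\begin{equation}\label{gron}
\big|\Gamma^{(4)}_\bz(v)-\Gamma^{(4)}_{\bz'}(v)\big|\ll\rho^{-1}|J_{v_1}(\bz)-J_{v_1}(\bz')|\qquad(v,v_1\in I).
\end{equation}

Divide $I$ into a bounded number of equal intervals $I_1=[v_1,v_1+\rho_1]$, and consider one of them. For $\bz\in2B$ put
\[w_i=T\rho_1^i\,\Gamma_\bz^{(i)}(v_1)/i!\quad(0\le i\le3),\qquad Y_\bw(h)=T\,\Gamma_\bz(v_1+\rho_1h).\]
The map $\bz\mapsto\bw$ is injective, with Jacobian $\gg T^4\rho^6\Delta$ in modulus. Its image $\mc D$ is a compact set on which $|\bw|\ll T$. By \eqref{gron},
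\[\big|Y_\bw^{(4)}-Y_{\bw'}^{(4)}\big|\ll(\rho_1/\rho)\,|\bw-\bw'|\qquad(\bw,\bw'\in\mc D).\]
So \eqref{lip} holds on $\mc D$ if $\rho_1/\rho$ is a small enough constant. We extend the family to all of $\R^4$, preserving \eqref{lip}, by prescribing the Taylor coefficients $\bw$ at $0$ and setting
\[Y^{(4)}_\bw(h)=\min_{\bw'\in\mc D}\big(Y^{(4)}_{\bw'}(h)+\delta_0|\bw-\bw'|\big).\]

Let
\[F(h,y)=Q^{-1}\,\overline{b(v_1+\rho_1h)}\;b(y/T),\qquad g(h)=|b(v_1+\rho_1h)|.\]
Then $F$ is admissible and $|F|\le g$. Since $\rho_1T^{-1/2}\gg T^{-7/12}$, it follows from \eqref{hypb} that $g$ satisfies the hypothesis of Lemma \ref{lem4} (with a constant multiple of $T$), and that $\int g^2\le Q$. Consequently, uniformly in $\omega$,
\begin{equation}\label{leb}
\int_{2B}|M(F_\omega,Y_{\bw(\bz')})|^{12}\,d\bz'\ll Q\,T^{-3+\ve}\rho^{-6}\Delta^{-1}.
\end{equation}

We have $K_{I_1}(\bz)=Q\,M(\chi F,Y_{\bw(\bz)})$, where $\chi(h)=|\gamma'_{z_2}(v_1+\rho_1h)|$ has bounded $C^1$ norm. If $|\bz-\bz'|\le1/T$, the function $Y_{\bw(\bz)}-Y_{\bw(\bz')}$ also has bounded $C^1$ norm. For $\bz\in B$, Lemma \ref{lem1} therefore gives
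\[|K_{I_1}(\bz)|^{12}\ll Q^{12}\,T^4\int_{|\bz'-\bz|\le1/T}\mathbb E_\omega|M(F_\omega,Y_{\bw(\bz')})|^{12}\,d\bz'.\]
Integrating against $\sigma$, and using \eqref{frost} and \eqref{leb}, we get
\[\int_B|K_{I_1}|^{12}\,d\sigma\ll Q^{13}\,T^{1-2\alpha+\ve}\rho^{-6}\Delta^{-1}.\]
The lemma follows on summing over $I_1$ and over the $O(\Delta^{-4})$ balls.
\end{proof}

We return to \eqref{cauchy}. The set $c_1=c_2$ is $\sigma$-null. For $\lambda$ a power of 2, let $\Sigma_\lambda$ be the part of $\int|K|\,d\sigma$ with $\lambda\le|c_1-c_2|<2\lambda$. From \eqref{hypb} and \eqref{frost},
\begin{equation}\label{triv}
\Sigma_\lambda\ll Q\lambda^\alpha .
\end{equation}

Given $\bz$ in this range, remove the point $v_0$ of Lemma \ref{lem5} from the interior of $\gamma_{z_2}(U)$. Decompose the remaining open set into the maximal dyadic intervals $I$ whose concentric triples lie in it. There are $O(1)$ such intervals of each length. Each is at distance at least $|I|$ from $v_0$, so that $\bz$ satisfies \eqref{good} on $I$ for a suitable $C$. The intervals shorter than $T^{-1/12}$ lie within $O(T^{-1/12})$ of three points, and by \eqref{hypb} they contribute $O(QT^{-1/12})$ to $K(\bz)$. Hence
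\[|K(\bz)|\ll QT^{-1/12}+\sum_{\rho\ge T^{-1/12}}\rho\,\Bigg(\sum_{|I|=\rho}\mathbf 1_{\mc S(I,\lambda)}(\bz)\,|K_I(\bz)|^{12}\Bigg)^{1/12}.\]
Here $\rho$ runs over powers of 2, and $I$ over all the $O(1/\rho)$ dyadic subintervals of $V$ of length $\rho$.

We integrate, using H\"older's inequality, \eqref{frost} and Lemma \ref{lem6}. The powers of $\rho$ cancel, and we obtain
\begin{equation}\label{main}
\Sigma_\lambda\ll Q\lambda^\alpha T^{-1/12}+Q^{13/12}\,T^\ve\,\big(T^{1-2\alpha}\lambda^{11\alpha-10}\big)^{1/12}.
\end{equation}
If $\alpha=1$, the sum of \eqref{main} over $\lambda\le1$ is $O(Q^{13/12}T^{-1/12+\ve})$.

If $\alpha<1$, put $\lambda_0=T^{-(2\alpha-1)/(\alpha+10)}$. We use \eqref{triv} for $\lambda\le\lambda_0$ and \eqref{main} for $\lambda>\lambda_0$. Since $\alpha/(\alpha+10)>1/21$, this gives
\[\sum_\lambda\Sigma_\lambda\ll Q^{13/12}\,T^\ve\big(\lambda_0^\alpha+T^{-(2\alpha-1)/12}\big)\ll Q^{13/12}\,T^{-(2\alpha-1)/21+\ve}.\]
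In view of \eqref{cauchy}, Theorem \ref{thm4} is proved. \qed

\section{Major arc, and the proofs of Theorems \ref{thm1}--\ref{thm3}}\label{sec5}

Fix $c_*\in(1,25/24)$, and take $\delta$, $U$, $\alpha$, $\nu$, $\kappa$ as in Theorem \ref{thm4}. Fix $\beta>0$ with
\begin{equation}\label{beta}
25\beta<24\kappa(1+\beta).
\end{equation}
Since $\kappa\le1/24$, this implies $\beta<1/24$, and hence $\beta<\kappa$. Let $N$ run through the sequence $e^{m\delta}$, $m\in\mathbb N$, and write
\[\mc L=\log N,\qquad Q=N^\beta,\qquad T_0=N^{1/5},\qquad T_1=N^{1+\beta}.\]
Take a smooth $\phi\ge0$, supported in $[-1,1]$, with integral 1. We represent the primes by the function
\[a(u)=\sum_{N/100<p\le100N}\frac{\log p}p\;T_1\,\phi\Big(T_1\Big(u-\log\frac pN\Big)\Big).\]
For any interval $J$,
\begin{equation}\label{abounds}
a\ll Q\mc L,\quad a'\ll T_1Q\mc L,\quad\int_\R a\ll1,\quad\int_Ja\ll(|J|+N^{-1})\mc L .
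\end{equation}
In particular $\|a\|_2^2\ll Q\mc L$.

Call $c\in[c_*-\delta,c_*+\delta]$ \emph{good} if, for all large $N$ in our sequence,
\begin{equation}\label{pos}
\int_Ua(u)\,a(\gamma_{c,\ell}(u))\,du\ge\delta\qquad\text{for every }\ell\in[-\delta,\delta].
\end{equation}
The good exponents form a Borel set, which does not depend on $\nu$.

\begin{lem}\label{lem7}
With respect to $\nu$, almost every $c$ is good.
\end{lem}

\begin{proof}
Let $\widehat\Phi$ be smooth and even, equal to 1 on $[-1,1]$ and supported in $[-2,2]$. Put $\Phi_T(u)=T\Phi(Tu)$. Then
\[a=a*\Phi_{T_0}+\sum_Tb_T,\qquad b_T=a*(\Phi_T-\Phi_{T/2}),\]
where $T=2T_0,4T_0,\ldots$ and the series converges uniformly. We substitute this for the second factor in \eqref{pos}.

\emph{The major arc.} Ingham \cite{ing} showed that $\sum_{x<p\le x+y}\log p\sim y$ for $x^{5/8+\ve}\le y\le x$. Hence $\int_Ja=(1+o(1))|J|$, uniformly for intervals $J\subset[-4,4]$ of length $N^{-1/4}$. As $T_0N^{-1/4}\to0$, it follows that $a*\Phi_{T_0}=1+o(1)$ uniformly on $[-2,2]$. This term therefore contributes $2\delta+o(1)$ to \eqref{pos}, uniformly in $c$ and $\ell$.

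\emph{The minor arc.} Let
\[W_T=\int\sup_{|\ell|\le\delta}\left|\int_Ua(u)\,b_T(\gamma_{c,\ell}(u))\,du\right|d\nu(c).\]
The spectrum of $b_T$ lies in $\{T/2\le|t|\le2T\}$, and \eqref{abounds} gives
\[b_T\ll\mc L\min\big(1+T/N,\ Q,\ QT_1/T\big).\]
The mean of $|b_T|$ on any interval of length at least $T^{-2/3}$ is $O(\mc L)$. For $T\le N^{3/2}$ this follows from the last bound in \eqref{abounds}, while for larger $T$ we have $QT_1/T\le1$. So Theorem \ref{thm4} applies to $b_T$ after division by a constant multiple of $\mc L$. It yields
\begin{align*}
\sum_{T>N}W_T&\ll\mc L^2Q^{1/2}\sum_{T>N}\min(T/N,Q)^{13/24}\,T^{-\kappa+\ve}\ll N^\ve Q^{25/24}T_1^{-\kappa},\\
\sum_{N^{1/2}<T\le N}W_T&\ll N^{(\beta-\kappa)/2+\ve}.
\end{align*}

For $T\le N^{1/2}$, we first divide $U$ into intervals of length $\asymp1/N$ and replace $a$ by its mean on each of them. The new function is $O(\mc L)$. Since $b_T'\ll T\mc L$, the error incurred is $O(T\mc L/N)$. Theorem \ref{thm4} now gives
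\[\sum_{T\le N^{1/2}}W_T\ll N^\ve\big(T_0^{-\kappa}+N^{-1/2}\big).\]

By \eqref{beta}, each of the three bounds is a negative power of $N$. So the set of $c$ for which the minor arc contributes more than $\delta/2$ in modulus, for some $\ell$, has $\nu$-measure bounded by a negative power of $N$. These bounds are summable over our sequence, and the Borel--Cantelli lemma completes the proof.
\end{proof}

For $X=R^{1/c}$, let $\mc N(R,\tau)$ be the set of pairs of primes with
\[X/4<p_1,p_2\le3X/4,\qquad|p_1^c+p_2^c-R|<\tau .\]

\begin{lem}\label{lem8}
Let $c\in(1,1+\beta)$ be good. For all large $R$, and uniformly for $X^{c-1-\beta}\log X\le\tau\le1$,
\[\#\mc N(R,\tau)\gg\frac{\tau X^{2-c}}{(\log X)^2}.\]
\end{lem}

\begin{proof}
Choose $N$ in our sequence with $|\log(X/N)|\le\delta/2$. We integrate \eqref{pos} over the $\ell$ with $|(Ne^\ell)^c-R|\le\tau/2$, which form an interval of length $\gg\tau/R$. Change variables from $(u,\ell)$ to $(u,v)$, where $v=\gamma_{c,\ell}(u)$. The Jacobian is $\asymp1$, so the image region $\mc R$ satisfies
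\[\iint_{\mc R}a(u)a(v)\,du\,dv\gg\tau/R .\]
Each pair $p_1,p_2$ contributes $O(X^{-2}(\log X)^2)$ to this integral. It contributes nothing unless the point $(\log(p_1/N),\log(p_2/N))$ is within $O(1/T_1)$ of $\mc R$, in which case
\[|p_1^c+p_2^c-R|\le\tau/2+O(R/T_1)<\tau .\]
Such a pair also has $(p_1/X)^c=t_*+O(\delta)$ and $(p_2/X)^c=1-t_*+O(\delta)$. As $\delta$ is small, it belongs to $\mc N(R,\tau)$.
\end{proof}

To pass to integer parts we need an upper bound, which holds for every $c$.

\begin{lem}\label{lem9}
Fix $c\in(1,25/24)$ and $0<\tau<1/4$. For $R>R_0(c,\tau)$, the number of pairs in $\mc N(R,\tau)$ with $\|p_1^c\|<\tau$ is
\[\ll\frac{\tau^2X^{2-c}}{(\log X)^2},\]
where the implied constant does not depend on $\tau$.
\end{lem}

\begin{proof}
Let $J=(X/4,3X/4]$ and $\psi(x)=(R-x^c)^{1/c}$. The pairs in question satisfy $|p_2-\psi(p_1)|\le\xi$, where $\xi$ is a suitable constant multiple of $\tau X^{1-c}$.

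Let $\lambda_d$ be upper bound sieve weights of level $L=X^{1/100}$ \cite[Lemma 6.3]{ik}. Thus $|\lambda_d|\le1$, $\lambda_d=0$ for $d>L$, and $0\le\sum\lambda_d/d\ll1/\log X$. The sum $\sum_{d\mid n}\lambda_d$ is nonnegative for all integers $n$, and equals 1 for primes $n>L$. Take a Schwartz function $\varphi\ge\mathbf 1_{[-1,1]}$ with $\widehat\varphi$ supported in $[-1,1]$. The number of pairs is at most
\[\sum_{d_1,d_2}\lambda_{d_1}\lambda_{d_2}\sum_{\substack{n\in J\\d_1\mid n}}\ \sum_{m\in\mathbb Z}\varphi\Big(\frac{d_2m-\psi(n)}\xi\Big)\sum_{l\in\mathbb Z}\varphi\Big(\frac{l-n^c}\tau\Big).\]
By Poisson summation, the product of the last two sums is
\[\frac{\xi\tau}{d_2}\sum_{h,j}\widehat\varphi\Big(\frac{h\xi}{d_2}\Big)\widehat\varphi(j\tau)\,e\Big(-\frac h{d_2}\psi(n)-jn^c\Big).\]
The term $h=j=0$ contributes $O(\xi\tau X(\log X)^{-2})$ in all, as required.

The remaining coefficients have total modulus $O(1)$. We detect the condition $d_1\mid n$ by additive characters. Since $L^2X^{4/5}=X^{0.82}$ is negligible, it suffices to show that
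\begin{equation}\label{vdc}
\sum_{n\in J}e(f(n))\ll_\tau X^{4/5},\qquad f(x)=\theta\psi(x)+jx^c+\theta'x .
\end{equation}
Here $\theta=h/d_2$, $(h,j)\ne(0,0)$, and $\theta'$ is real. The quantity $Y=|j|+|\theta|X^{1-c}$ satisfies $X^{1-c}/L\le Y\ll_\tau1$, and
\[f''(x)=(c-1)x^{c-2}\big(cj-\theta R\,\psi(x)^{1-2c}\big).\]
On $J$, the function $R\psi^{1-2c}$ has size $\asymp X^{1-c}$ and derivative $\asymp X^{-c}$. Hence, outside an interval of length $O(X^{4/5})$,
\[\Delta\ll|f''|\ll X^{1/5}\Delta,\qquad\text{where }\Delta=YX^{c-11/5}.\]
We treat that interval trivially. Van der Corput's estimate \cite[Theorem 2.2]{gk} bounds the rest of the sum by
\[\ll X^{6/5}\Delta^{1/2}+\Delta^{-1/2}\ll_\tau X^{0.63}.\]
This proves \eqref{vdc}.
\end{proof}

We can now finish the proofs. Let $c\in(1,1+\beta)$ be good. Taking $\tau=R^{-\eta}$ in Lemma \ref{lem8}, we obtain \eqref{lowA} for all large $R$, provided that $0\le\eta<(1+\beta)/c-1$.

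Next take $R=r+1$, and let $\tau$ be a small constant. By Lemmas \ref{lem8} and \ref{lem9}, there are $\gg X^{2-c}(\log X)^{-2}$ pairs in $\mc N(R,\tau)$ for which the fractional part of $p_1^c$ lies in $[\tau,1-\tau]$. Each of these pairs satisfies
\[r-[p_1^c]<p_2^c<r-[p_1^c]+1,\]
and so solves \eqref{eqn}. Thus \eqref{lowB} holds for all large $r$.

It remains to choose the parameters. Note that countably many of the intervals $[c_*-\delta,c_*+\delta]$ cover $(1,25/24)$.
\medskip

(i) \textbf{Theorems \ref{thm1} and \ref{thm2}.} Let $\nu$ be Lebesgue measure, so that $\alpha=1$ and $\kappa=1/24$. Then \eqref{beta} holds for every $\beta<1/24$. Apply Lemma \ref{lem7} along a sequence of $\beta$ increasing to $1/24$. \qed
\medskip

(ii) \textbf{Theorem \ref{thm3}.} Let $\alpha=\frac12+22\beta$, so that $\kappa=22\beta/21$ and \eqref{beta} holds. Suppose that the exponents in $[c_*-\delta,c_*+\delta]$ that are not good formed a set of dimension greater than $\alpha$. By Frostman's lemma \cite[Theorem 8.8]{mat}, this Borel set would carry a nonzero measure $\nu$ with $\nu(J)\le|J|^\alpha$ for all intervals $J$. This contradicts Lemma \ref{lem7}. \qed

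\begin{thebibliography}{99}

\bibitem{bak} R. Baker, \emph{Some Diophantine equations and inequalities with primes}, arXiv preprint, August 2020.

\bibitem{bak2} R. Baker, \emph{The exceptional set for integers of the form $[p_1^c]+[p_2^c]$}, arXiv:2111.09869.

\bibitem{bghs} D. Beltran, S. Guo, J. Hickman and A. Seeger, \emph{Sobolev improving for averages over curves in $\mathbb R^4$}, Adv. Math. \textbf{393} (2021), 108089.

\bibitem{bhs} D. Beltran, J. Hickman and C. D. Sogge, \emph{Variable coefficient Wolff-type inequalities and sharp local smoothing estimates for wave equations on manifolds}, Anal. PDE \textbf{13} (2020), 403--433.

\bibitem{bd} J. Bourgain and C. Demeter, \emph{The proof of the $l^2$ decoupling conjecture}, Ann. of Math. \textbf{182} (2015), 351--389.

\bibitem{bdg} J. Bourgain, C. Demeter and L. Guth, \emph{Proof of the main conjecture in Vinogradov's mean value theorem for degrees higher than three}, Ann. of Math. \textbf{184} (2016), 633--682.

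\bibitem{cgy} M. Chen, S. Guo and T. Yang, \emph{A multi-parameter cinematic curvature}, arXiv:2306.01606.

\bibitem{gk} S. W. Graham and G. Kolesnik, \emph{Van der Corput's Method of Exponential Sums}, Cambridge University Press, 1991.

\bibitem{ggl} L. Guo, V. Z. Guo and L. Lu, \emph{Additive problems on $\lfloor p^c\rfloor$}, arXiv:2505.19833.

\bibitem{hklo} S. Ham, H. Ko, S. Lee and S. Oh, \emph{Remarks on dimension of unions of curves}, Nonlinear Anal. \textbf{229} (2023).

\bibitem{hls} G.-D. Hong, C.-W. Liang and C.-Y. Shen, \emph{Peres--Schlag's nonempty-interior problem and a shifted-product variant for product sets}, arXiv:2607.00372.

\bibitem{ing} A. E. Ingham, \emph{On the difference between consecutive primes}, Quart. J. Math. \textbf{8} (1937), 255--266.

\bibitem{ik} H. Iwaniec and E. Kowalski, \emph{Analytic Number Theory}, American Mathematical Society, 2004.

\bibitem{kon} S. V. Konyagin, \emph{An additive problem with fractional powers}, Math. Notes \textbf{73} (2003), 594--597.

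\bibitem{kum} A. V. Kumchev, \emph{A binary additive equation involving fractional powers}, Int. J. Number Theory \textbf{5} (2009), 281--292.

\bibitem{lap1} M. B. S. Laporta, \emph{On a binary Diophantine inequality involving prime numbers}, Acta Math. Hungar. \textbf{83} (1999), 179--187.

\bibitem{lap2} M. B. S. Laporta, \emph{On a binary problem with prime numbers}, Math. Balkanica \textbf{13} (1999), 119--123.

\bibitem{llo} J. Lee, S. Lee and S. Oh, \emph{The elliptic maximal function}, arXiv:2305.16221.

\bibitem{mat} P. Mattila, \emph{Geometry of Sets and Measures in Euclidean Spaces}, Cambridge University Press, 1995.

\bibitem{pt} Zh. H. Petrov and D. I. Tolev, \emph{On an equation involving fractional powers with one prime and one almost prime variables}, arXiv:1604.03885.

\bibitem{ps} I. I. Piatetski-Shapiro, \emph{On a variant of the Waring--Goldbach problem}, Mat. Sbornik \textbf{30} (1952), 105--120.

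\bibitem{prs} M. Pramanik and A. Seeger, \emph{$L^p$ regularity of averages over curves and bounds for associated maximal operators}, Amer. J. Math. \textbf{129} (2007), 61--103.

\bibitem{rss} O. E. Raz, M. Sharir and J. Solymosi, \emph{Polynomials vanishing on grids: the Elekes--R\'onyai problem revisited}, Amer. J. Math. \textbf{138} (2016), 1029--1065.

\bibitem{tol} D. I. Tolev, \emph{On a Diophantine inequality involving prime numbers}, Acta Arith. \textbf{61} (1992), 289--306.

\bibitem{wol} T. Wolff, \emph{Local smoothing type estimates on $L^p$ for large $p$}, Geom. Funct. Anal. \textbf{10} (2000), 1237--1288.

\end{thebibliography}

\end{document}
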